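\documentclass[11pt]{article}
\usepackage[a4paper, total={6in, 8.5in}]{geometry}
\usepackage{times,amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\vol}{\mathrm{vol}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\title{Wall-crossing and the Gromov width\\ of aspherical symplectic 4-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The Gromov width of a closed symplectic manifold is bounded above by a function of its volume. The classical obstructions to attaining this bound come from holomorphic spheres, and an aspherical manifold has none of these. We construct closed aspherical symplectic $4$-manifolds for which the bound is not attained. For these manifolds the obstruction applies to every symplectic form in an open set of cohomology classes. The proof uses a path of symplectic forms on the blow-up, along which a holomorphic curve of impossibly small genus would have to appear.
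\end{abstract}

\section{Introduction}

Let $(X,\omega)$ be a closed, connected symplectic $4$-manifold with canonical class $K$. We identify $2$-dimensional homology classes with their Poincar\'e duals, and write $\omega^2=\int_X\omega\wedge\omega$. The \emph{Gromov width} $c_G(X,\omega)$ is the supremum of the numbers $\pi r^2$ such that the ball of radius $r$ in $\C^2$ embeds symplectically in $X$. Comparing volumes gives
\begin{equation}\label{eq:volume}
c_G(X,\omega)\leq \sqrt{\omega^2}.
\end{equation}
When equality holds, one says that $X$ is \emph{fully filled} by a ball.

The classical cases of strict inequality in \eqref{eq:volume} are explained by holomorphic spheres \cite{gromov,mp}; see \cite{schlenk} for a survey. Latschev, McDuff and Schlenk \cite[\S 1]{lms} give the absence of such spheres as the reason to expect that tori are fully filled. The general question is whether every closed aspherical symplectic $4$-manifold is fully filled by a ball. The answer is yes if $b^+(X)=1$, by work of Biran, McDuff, and Li and Liu \cite{biran,mcduff,liliu}. It is also yes for linear forms on the $4$-torus \cite{lms}, and Entov and Verbitsky \cite{ev} extended this to tori of all dimensions. Our main result is that in general the answer is no.

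\begin{theorem}\label{thm:main}
There are infinitely many homotopy types of closed aspherical $4$-manifolds $X$ with the following property. There is a non-empty open set $\mathcal U\subset H^2(X;\R)$ of classes represented by symplectic forms, such that every symplectic form $\omega$ with $[\omega]\in\mathcal U$ satisfies
\[
c_G(X,\omega)<\sqrt{\omega^2}.
\]
\end{theorem}

To our knowledge, these are the first closed aspherical symplectic manifolds shown not to be fully filled by a ball. By contrast, every closed symplectic $4$-manifold is fully filled by sufficiently many equal balls \cite{biran-stab,bho}.

Our second result is the obstruction behind Theorem \ref{thm:main}. Call $F\in H^2(X;\R)$ a \emph{genus bound} if $F\cdot[C]\leq 2g-2$ for every map to $X$ from a closed, connected, oriented surface $C$ of genus $g\geq1$.

\begin{theorem}\label{thm:obstruction}
Let $(X,\omega)$ be a closed aspherical symplectic $4$-manifold with $b^+=2$, $b_1=1$ and $K^2>0$. Suppose that $K\cdot\omega<\sqrt{\omega^2}$, and that some genus bound $F$ satisfies
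\begin{equation}\label{eq:main}
F\cdot\omega>2K\cdot\omega+2\sqrt{\omega^2}.
\end{equation}
Then $c_G(X,\omega)<\sqrt{\omega^2}$.
\end{theorem}

Here is a sketch of the argument. A ball which nearly fills $X$ gives a symplectic form on the blow-up. We join it to a second form, obtained by inflating along a canonical curve. Together with Taubes's parameter, this path gives a rectangle of Seiberg--Witten equations. Since $b^+=2$, reducible solutions occur in codimension two, and a winding number on the boundary of the rectangle detects them. This produces holomorphic curves in classes close to $k\omega$, with a point of multiplicity about $k\sqrt{\omega^2}$. By adjunction, $2g-2$ is at most about $k$ times the right side of \eqref{eq:main}, which contradicts the genus bound.

Most of the work is in finding a manifold which satisfies \eqref{eq:main} and has $b^+$ as small as $2$. We begin with the product of two surfaces of genus two. Inflating along two disjoint graphs makes the two sides of \eqref{eq:main} agree to leading order. A further symplectic surface, made from a twisted graph and a torus, decides the next order in our favor. We then pass to a commensurable manifold and lower $b^+$ by three Luttinger surgeries, all of which preserve the genus bound.

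The use of the Seiberg--Witten equations on families of symplectic forms is due to Kronheimer \cite{kronheimer}; see also \cite{liliu-family,smirnov}. The step from a large ball to a curve resembles Demailly's passage from Seshadri constants to sections of line bundles \cite{demailly}. Configurations of disjoint graphs are familiar from the theory of Kodaira fibrations \cite{cr}. Inflation was introduced by Lalonde and McDuff \cite{lm}, and the use of Luttinger surgery to reduce Betti numbers follows Fintushel, Park and Stern \cite{fps}.

\bigskip
\noindent\textbf{The simplicial norm}

\smallskip
\noindent Let $\|\cdot\|$ be Gromov's simplicial seminorm on $H_2(X;\R)$. A surface of genus $g\geq1$ represents a class of norm at most $4g-4$. By the Hahn--Banach theorem there is therefore a genus bound $F$ with $F\cdot\omega=\|\omega\|/2$, and Theorem \ref{thm:obstruction} takes the following form.

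\begin{corollary}
Let $(X,\omega)$ be closed and aspherical, with $b^+=2$, $b_1=1$, $K^2>0$ and $K\cdot\omega<\sqrt{\omega^2}$. If $X$ is fully filled by a ball, then $\|\omega\|\leq 4K\cdot\omega+4\sqrt{\omega^2}$.
\end{corollary}

\medskip
\noindent\textbf{Outline\;\;} Section \ref{sec:curves} deduces Theorem \ref{thm:obstruction} from Proposition \ref{prop:curves}, an existence result for holomorphic curves along a path of symplectic forms. Section \ref{sec:examples} constructs the examples and proves Theorem \ref{thm:main}. The gauge theory needed for Proposition \ref{prop:curves} is in Appendix \ref{appendix}.

\section{Curves in the blow-up}\label{sec:curves}

We state the existence result, then record the constraint that a genus bound puts on holomorphic curves, and finally combine the two. A \emph{$J$-holomorphic curve} will mean a finite sum $\sum m_iC_i$ of distinct, irreducible, somewhere injective curves with positive integer multiplicities.

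\begin{prop}\label{prop:curves}
Let $Z$ be a closed $4$-manifold with $b^+=2$ and $b_1=1$. Let $(\sigma_t,J_t)$, $0\leq t\leq1$, be a smooth path of symplectic forms and compatible almost complex structures, with canonical class $K_Z$. Let $\xi_t\in H^2(Z;\R)$ be a continuous path with $\xi_t^2>0$ and $\xi_t\cdot\sigma_t=0$. Suppose that $\beta\in H^2(Z;\R)$ has $\beta^2=0$ and satisfies:
\begin{enumerate}
\item[{\rm(i)}] $\beta\cdot\sigma_0<0$ and $\beta\cdot\sigma_1<0$;
\item[{\rm(ii)}] $\beta\cdot\xi_t$ vanishes for exactly one $t$, it changes sign there, and $\beta\cdot\sigma_t>0$ for this $t$.
\end{enumerate}
Let $B_k\in H^2(Z;\Z)$ satisfy $B_k^2-K_Z\cdot B_k\geq0$ and $B_k/\lambda_k\to\beta$, where $\lambda_k\to\infty$. Then for each large $k$ there is a $t$ such that $B_k$ is represented by a $J_t$-holomorphic curve.
\end{prop}

For the rest of this section, $X$ is as in Theorem \ref{thm:obstruction} and $Z=X\#\overline{\mathbb{CP}}^2$. The exceptional class is $E$, so that $E^2=-1$ and $K_Z=K+E$.

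\begin{lemma}\label{lemma:genus}
Let $\sigma_t$ be a path of symplectic forms on $Z$ with canonical class $K_Z$, and let $J_t$ be a generic path of compatible almost complex structures. If a class $B$ with $B\cdot E\geq0$ is represented by a $J_t$-holomorphic curve for some $t$, then
\[
F\cdot B\leq B^2+K_Z\cdot B.
\]
\end{lemma}

\begin{proof}
Let $C$ be a somewhere injective $J_t$-holomorphic curve of genus $g$. Its index is $2(g-1-K_Z\cdot C)$. Along a generic path the index is at least $-1$, see \cite[Ch.~2]{wendl}, and being even it is non-negative. Together with the adjunction inequality, this gives
\[
K_Z\cdot C\leq g-1,\qquad 2g-2\leq C^2+K_Z\cdot C.
\]
If $g=0$, then $[C]$ is a multiple of $E$ because $X$ is aspherical, and these inequalities force $[C]=E$. If $g\geq1$, they give $C^2\geq0$. In that case we also have $F\cdot C\leq C^2+K_Z\cdot C$, by applying the genus bound to the projection of $C$ to $X$.

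Write $B=D+jE$, where $j\geq0$ and $D=\sum m_iC_i$ is the sum of the components of positive genus. Distinct components intersect non-negatively, so $D^2\geq\sum m_iC_i^2$. Hence
\[
F\cdot B=F\cdot D\leq D^2+K_Z\cdot D=B^2+K_Z\cdot B-2j\,B\cdot E-(j^2-j),
\]
which proves the lemma.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:obstruction}]
Scale $\omega$ so that $\omega^2=1$. By Taubes \cite{taubes-swgr}, the class $K$ is represented by an embedded symplectic surface $C$, possibly disconnected. Each component $C_i$ has $K\cdot C_i=C_i^2$, so that $C_i^2=g(C_i)-1$ by adjunction. There are no symplectic spheres in $X$, so $C_i^2\geq0$ for all $i$, and $C_i^2\geq1$ for some $i$.

We have $0<K\cdot\omega<1\leq K^2$. Thus $\omega$ and $K$ span a positive definite plane. Give it an orthonormal basis $e_1=[\omega]$, $e_2$ with $K\cdot e_2>0$. Let
\[
e=\cos\phi\;e_1+\sin\phi\;e_2,
\]
where $\phi>0$ is less than the angle from $e_1$ to $K$, and is so small that
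\begin{equation}\label{eq:e}
K\cdot e<1,\qquad F\cdot e>2K\cdot e+2.
\end{equation}
We claim that $c_G(X,\omega)\leq\cos\phi$. Suppose instead that a closed ball of capacity $c>\cos\phi$ embeds.

Blowing up this ball gives a symplectic form on $Z$ in the class $\omega-cE$, see \cite{mp}. Shrink the ball to a small capacity $\delta$, and move it to a ball centered on a component of $C$ of positive square and adapted to $C$. This is the first part of a path of symplectic forms on $Z$. At its end, the proper transform of $C$ is a symplectic surface in the class $K-E$, all of whose components have non-negative square. Inflation along it \cite{lm,mcduff} continues the path through the classes
\[
\omega+\tau K-(\delta+\tau)E,\qquad 0\leq\tau\leq T,
\]
for any $T$. Let $\psi$ be the angle from $e_1$ to $\omega+\tau K$, with $\psi=0$ on the first part of the path. Put $\xi=-\sin\psi\;e_1+\cos\psi\;e_2$ and $\beta=e-E$.

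We check the hypotheses of Proposition \ref{prop:curves}. At the two ends of the path, $\beta\cdot\sigma$ equals
\[
\cos\phi-c\qquad\text{and}\qquad\cos\phi-\delta+T(K\cdot e-1).
\]
Both are negative for large $T$. Next, $\beta\cdot\xi=\sin(\phi-\psi)$. For large $T$ this has exactly one zero, at a value of $\tau$ independent of $\delta$, and it changes sign there. At that point
\[
\beta\cdot\sigma=\sqrt{(\omega+\tau K)^2}-\tau-\delta\geq\sqrt{1+\tau^2}-\tau-\delta,
\]
which is positive for small $\delta$. So (i) and (ii) hold.

Conditions (i), (ii) and \eqref{eq:e} persist if $e$ is replaced by a nearby class of square one. We may therefore assume that $e=A/a$, where $A$ is integral and $a=\sqrt{A^2}$ is irrational. Indeed, take $A=\ell A_0+A_1$ with $A_0,A_1$ integral, $A_0$ close in direction to $e$, and $(A_0\cdot A_1)^2\neq A_0^2A_1^2$. Then $A^2$ is a quadratic polynomial in $\ell$ with distinct roots, so it is a non-square for infinitely many positive integers $\ell$.

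For large $k$, let $\mu_k$ be the positive root of $\mu^2+\mu=k^2a^2-kK\cdot A$. Then $\mu_k-ka$ converges. As $a$ is irrational, we can pass to a subsequence on which the fractional part of $\mu_k$ tends to zero. Put $m_k=\lfloor\mu_k\rfloor$ and $B_k=kA-m_kE$. Then $B_k/ka\to\beta$, and
\[
0\leq B_k^2-K_Z\cdot B_k=(\mu_k-m_k)(\mu_k+m_k+1)=o(k).
\]
Apply Proposition \ref{prop:curves} with a generic path $J_t$, and then Lemma \ref{lemma:genus}. We obtain
\[
kF\cdot A\leq B_k^2+K_Z\cdot B_k=2kK\cdot A+2m_k+o(k).
\]
Dividing by $ka$ gives $F\cdot e\leq2K\cdot e+2$ in the limit, contrary to \eqref{eq:e}.
\end{proof}

\section{Graphs, tori and surgeries}\label{sec:examples}

This section constructs the manifolds of Theorem \ref{thm:main}. To see what is needed, suppose that $L$ and $\widehat R$ are classes orthogonal to $K$, with $L^2=F\cdot L=4$. For $\omega=nL+\widehat R$ we have
\[
F\cdot\omega-2K\cdot\omega-2\sqrt{\omega^2}\longrightarrow F\cdot\widehat R-L\cdot\widehat R\qquad\text{as }n\to\infty.
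\]
So we look for symplectic surfaces $L$ and $\widehat R$ which meet positively, and for which the limit is positive. These are found in Subsection \ref{subsec:surfaces}, and we inflate along them in Subsection \ref{subsec:inflation}. In Subsection \ref{subsec:tori} we pass to a manifold with $b_1=4$ and find three Lagrangian tori in it. The surgeries are done in Subsection \ref{subsec:surgery}.

\subsection{Surfaces in a product}\label{subsec:surfaces}

Let $\Sigma$ be the genus two surface obtained by doubling a symmetric pair of pants. The two halves meet along curves $a_0,a_1,a_2$, with indices mod $3$. The seams double to disjoint curves $b_{01},b_{12},b_{02}$, where $b_{ij}$ crosses each of $a_i$ and $a_j$ once. We use three orientation-preserving symmetries.
\begin{itemize}
\item The map $h$ is the rotation of order three composed with the hyperelliptic involution. It exchanges the halves, adds $1$ to all indices, and has no fixed points.
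\item The half-turn $s$ preserves each half and exchanges $a_1$ with $a_2$. It preserves the two sides of $a_0$, and its two fixed points lie on $b_{12}$.
\item The involution $s'=hs$ exchanges the halves, and exchanges $a_0$ with $a_1$. It exchanges the two sides of $a_2$, and its two fixed points lie on $a_2$. It acts on $b_{01}$ as a rotation.
\end{itemize}

Choose disjoint collars $A_i$ of the $a_i$, with oriented coordinates $(u,\theta)\in[-2,2]\times\R/2\pi\Z$. We arrange that $a_i=\{u=0\}$, that the seams are $\theta=0,\pi$, and that the symmetries act by $(u,\theta)\mapsto\pm(u,\theta)$ up to adding $\pi$ to $\theta$. Let $P$ and $Q$ be the components of the complement of the collars.

Write $b=b_{01}$, and take it to be $\theta=0$ in $A_0$ and $A_1$. Extend the coordinates over a strip $|\theta|<1$ around $b$, with $u$ now defined up to additive constants. We require that $u$ increases as $b$ passes in turn through $A_0,P,A_1,Q$. We also require that $s'$ is a translation in $u$ on the union $V$ of this strip with $A_0$ and $A_1$.

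Let $M=\Sigma\times\overline\Sigma$, where the bar reverses orientation. Primes denote coordinates and forms on the second factor, and we put
\[
x=u'-u,\qquad y=\theta'-\theta,\qquad\vol=du\wedge d\theta\wedge d\theta'\wedge du'.
\]
Graphs of maps $\Sigma\to\Sigma$ are oriented by the first factor. The diagonal $\Delta$ then has $\Delta^2=2$, and a fixed point of index $-1$ is a \emph{positive} intersection of a graph with $\Delta$. The involution $\gamma=(s,s')$ of $M$ takes $\Delta$ to the graph of $h$, which is disjoint from $\Delta$.

We now define a graph $S$ and a torus $N$. Choose a vector field $v$ on $P\cup Q$ with the following properties.
\begin{itemize}
\item It equals $\partial_u\pm\partial_\theta$ near the ends $u=\pm2$ of $A_0$ and $A_1$, and $\partial_u$ near the ends of $A_2$.
\item Its only zeros are non-degenerate saddles $p\in b\cap P$ and $q\in b\cap Q$.
\item Along $b$, the component $v_\theta$ vanishes only at $p$ and $q$, and has negative derivative there.
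\end{itemize}
Such a field can be written down near the boundary and near $b$. It extends without further zeros, because each of $P$ and $Q$ has Euler characteristic $-1$ and is not separated by $b$.

For small $\varepsilon>0$, let $f:\Sigma\to\Sigma$ be the time-$\varepsilon$ flow of $v$ on $P\cup Q$, and let
\[
f(u,\theta)=(u+\varepsilon,\ \theta+m_i(u))\qquad\text{on }A_i.
\]
Here $m_2=0$. The functions $m_0$ and $m_1$ are non-increasing, equal to $-\varepsilon$ near $u=-2$, and equal to $\varepsilon-4\pi$ near $u=2$. We take $m_0'<0$ between these extreme values, and $m_1=-2\pi$ on $[-3/2,3/2]$. The Jacobian of $f$ is close to $1$, and its fixed points are $p$ and $q$. Let $S$ be the graph of $f$.

For $0<\varepsilon'\ll\varepsilon$, let $\tilde b\subset V$ be the closed curve $\theta=\nu(u)$ defined as follows.
\begin{itemize}
\item In $P\cup Q$ we have $\nu=\varepsilon'v_\theta(u,0)$.
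\item In $A_1$, the function $\nu$ increases weakly from $-\varepsilon'$ to $\varepsilon'$, and vanishes on $[-3/2,3/2]$.
\item In $A_0$, it decreases from $-\varepsilon'$ to $\varepsilon'-2\pi$, with $\nu(u+\varepsilon)$ an affine function of $m_0(u)$.
\end{itemize}
Thus $\tilde b$ is $b$ twisted once along $a_0$. Let $N=b\times\tilde b$, oriented by $du\wedge du'$.

Let $\mu$ be an area form on $\Sigma$ which is invariant under the symmetries and equals $du\wedge d\theta$ on the collars. Let $\rho$ be a closed $1$-form which equals $du$ on $V$, vanishes on $A_2$, and is non-negative along the oriented curve $s(b)$. To get $\rho$, extend the function $u$ over each of $P$ and $Q$, monotonically along $s(b)$ and as a constant near $A_2$. For small $\kappa>0$, the form
\[
\omega_0=2\mu-\mu'+\kappa\bigl(\rho\wedge\rho'+\gamma^*(\rho\wedge\rho')\bigr)
\]
is a $\gamma$-invariant symplectic form on $M$. It is positive on $\Delta$, $S$ and $N$.

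\begin{lemma}\label{lemma:R}
For small $\kappa$, the nodes of $S\cup N$ at $(p,p)$ and $(q,q)$ can be smoothed to give a connected, immersed, $\omega_0$-symplectic surface $R$ such that:
\begin{enumerate}
\item[{\rm(a)}] $R$ meets $\Delta$, and meets itself, only in the interior of $A_1\times A_1$;
\item[{\rm(b)}] $R$ is disjoint from $\gamma\Delta$, and meets $\gamma R$ transversely and positively;
\item[{\rm(c)}] $R\cdot\Delta=1$, and the normal bundle of $R$ has positive Euler number.
\end{enumerate}
\end{lemma}

\begin{proof}
Consider a map which is given along $b$ by $(u,0)\mapsto(U(u),\Theta(u))$. Its graph meets $N$ where the function
\[
D(u)=\nu(U(u))-\Theta(u)
\]
lies in $2\pi\Z$, and the sign of the intersection is that of $D'$.

For $\Delta$ we have $D=\nu$. So $N$ meets $\Delta$ negatively at $(p,p)$ and $(q,q)$, and otherwise only in the interior of $A_1\times A_1$. The total change of $\nu$ is $-2\pi$, so $N\cdot\Delta=-1$. For $S$, the function $D/\varepsilon$ is $C^1$-close to $-v_\theta$ in $P\cup Q$. There its only zeros are $p$ and $q$, and $D'>0$ at both. In $A_0$ it increases from $\varepsilon-\varepsilon'$ to $2\pi-\varepsilon+\varepsilon'$, and so gives no intersection. Thus at each of the two nodes, the local intersection numbers are
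\begin{equation}\label{eq:signs}
S\cdot N=+1,\qquad S\cdot\Delta=+1,\qquad N\cdot\Delta=-1.
\end{equation}

Fix one node, and choose an oriented complex coordinate $z_1$ on $TS$. When $\kappa=0$ the plane $TN$ is Lagrangian. It then has a complex coordinate $z_2$ for which $\omega_0=\omega_0|_{TS}+\mathrm{Re}(dz_1\wedge dz_2)$. Since $S\cdot N=+1$, this coordinate is oriented. For small $\kappa>0$, the $(1,1)$ part of $\omega_0$ has positive diagonal entries of orders $1$ and $\kappa$, and off-diagonal entries $O(\kappa)$. So $\omega_0$ tames this complex structure.

Extend $z_1,z_2$ to local coordinates in which $S$ and $N$ are the axes. By \eqref{eq:signs}, $\Delta$ is the graph of an orientation-reversing map. After rotating $z_2$, it is
\[
z_2=\lambda z_1+\lambda'\bar z_1+O(|z_1|^2),\qquad\lambda'>|\lambda|.
\]
Hence $\mathrm{Re}(z_1z_2)>0$ on a punctured neighborhood of the origin in $\Delta$. Replace the axes by the annulus $z_1z_2=-t\chi$, where $\chi\geq0$ is a cutoff of small support equal to $1$ near the origin, and $t>0$ is small. This annulus misses $\Delta$. It is complex where $\chi=1$ and $C^1$-close to the axes elsewhere, so it is symplectic. This proves (a). The normal Euler number of $R$ is $2+0+2\cdot2$, and $R\cdot\Delta=2-1$, which proves (c).

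For (b), note that $z$ and $f(z)$ are always either close together or near the same collar. The corresponding statement holds for $h(z)$ and $s'fs(z)$. So $\Delta\cup S$ is disjoint from $\gamma(\Delta\cup S)$. Also $N$ misses $\gamma\Delta$ because $h(b)=b_{12}$ misses $\tilde b$, and $N$ misses $\gamma N$ because $s(b)=b_{02}$ misses $b$. Finally, $f(s(b))$ meets $s'(\tilde b)$ only in $A_0$. There $s(b)$ is $\theta=\pi$, and $s'(\tilde b)$ is $\theta=\nu_1(u)$ with $\nu_1=\nu|_{A_1}$. The relevant function is $\nu_1(u+\varepsilon)-\pi-m_0(u)$, whose derivative is positive wherever its value is in $2\pi\Z$. So $S$ meets $\gamma N$ transversely and positively, and by symmetry the same is true of $N$ and $\gamma S$.
\end{proof}

Put $L=\Delta+\gamma\Delta$ and $\widehat R=R+\gamma R$, and let $F$ be twice the class of a fiber $\{z\}\times\overline\Sigma$. Graphs of degree one maps and products of curves are orthogonal to the canonical class of $M$. Therefore
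\begin{equation}\label{eq:numbers}
L^2=F\cdot L=F\cdot\widehat R=4,\qquad L\cdot\widehat R=2,\qquad K\cdot L=K\cdot\widehat R=0.
\end{equation}

\subsection{Inflation}\label{subsec:inflation}

We need the usual inflation forms, with a prescribed shape over part of the surface. Below, $g\geq0$ is a bump function of integral $1$, supported in a small interval $(-w,w)$.

\begin{lemma}\label{lemma:thom}
Let $C$ be a closed symplectic surface in a symplectic $4$-manifold $(M,\omega_0)$, with normal Euler number at least $0$. Let $C_0\subset C$ be a compact subsurface with non-empty connected complement. Suppose that near $C_0$ the oriented surface $C$ is cut out by a submersion $(f_1,f_2)$. If $w$ is small, then $C$ has a Thom form $\eta_C$, supported in a given neighborhood of $C$, such that
\[
\eta_C\wedge\eta_C\geq0,\qquad\eta_C\wedge\omega_0\geq0,\qquad\eta_C=g(f_1)g(f_2)\,df_1\wedge df_2\ \text{ near }C_0.
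\]
\end{lemma}

\begin{proof}
Choose a disk in $C\setminus C_0$, and extend $(f_1,f_2)$ over the complement of this disk. By the symplectic neighborhood theorem, we may assume that $\omega_0=\omega_0|_C+df_1\wedge df_2$ over an annulus surrounding the disk. We may also assume that the normal fibers over the disk are symplectic.

Outside the annulus and the disk, use the stated formula. Its square is zero. Its product with $\omega_0$ is non-negative, because the level sets of $(f_1,f_2)$ near $C$ are symplectic.

Over the annulus, change to a rotation-invariant bump form on $\R^2$ by adding $d(\chi\lambda)$. Here $\lambda$ is a compactly supported $1$-form on the fiber, and $\chi$ is a cutoff on the annulus. The extra term $d\chi\wedge\lambda$ contributes to neither product.

Over the disk, choose a unitary connection which is trivial near the boundary and has angular form $\alpha$ with $-d\alpha=\Omega\geq0$. This is possible by the assumption on the Euler number. Use the form $-H'(r)\,dr\wedge\alpha+H(r)\Omega$, where $H\geq0$ is the non-increasing, compactly supported function of the radius which matches the bump form. Its square is non-negative. If the support is small, then $\omega_0$ is positive on both the horizontal and the vertical planes, so each term has non-negative product with $\omega_0$.
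\end{proof}

For an immersed surface, we apply the lemma in the normal bundle and push the form forward. We do this for $\Delta$ and $R$. Over $A_1\times A_1$ we prescribe the defining functions
\[
(y,\ x)\ \text{ for }\Delta,\qquad(y-m_1(u),\ x-\varepsilon)\ \text{ for }S,\qquad(\theta,\ y-\nu(u'))\ \text{ for }N.
\]
We also prescribe defining functions for $R$ on small disks around the points of $R\cap\gamma R$. In each case the rest of the surface is connected. Let
\[
\vartheta=\eta_\Delta+\gamma^*\eta_\Delta,\qquad\eta=\eta_R+\gamma^*\eta_R.
\]

For small $w$, all pairwise products of $\omega_0$, $\eta$ and $\vartheta$ are non-negative. To see this, it remains to check the places where two different sheets meet, and Lemma \ref{lemma:R} lists these. Near $R\cap\gamma R$ the claim follows from positivity of the intersections. In $A_1\times A_1$ it follows from
\[
d(y-m_1(u))\wedge dx\wedge d\theta\wedge d(y-\nu(u'))=\bigl(\nu'(u')-m_1'(u)\bigr)\vol\geq0,
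\]
and from the same formula with $0$ in place of $m_1$. Consequently
\begin{equation}\label{eq:omega1}
\omega_1=\delta\omega_0+\eta+n\vartheta
\end{equation}
is a $\gamma$-invariant symplectic form for every $\delta>0$ and every positive integer $n$. It is deformation equivalent to $\omega_0$ through invariant forms.

We record the shape of $\omega_1$ on the block
\[
W=\{|u|\leq1,\ |u'|\leq1\}\subset A_1\times A_1.
\]
Assume $\varepsilon+w<1/4$. Let $G(x)$ be the primitive of $ng(x)+g(x-\varepsilon)$ which is $0$ for $x\leq-1/4$ and $n+1$ for $x\geq1/4$. Let $k(\theta)$ be the primitive of the $2\pi$-periodic extension of $g$ which equals $1/2$ on $[w,2\pi-w]$. Then on $W$,
\begin{equation}\label{eq:block}
\omega_0=2\,du\wedge d\theta+d\theta'\wedge du'+\kappa\,du\wedge du',\qquad\eta+n\vartheta=(dk-dG)\wedge g(y)\,dy.
\end{equation}
The common factor $g(y)\,dy$ is what will allow a Lagrangian torus to cross the inflated region.

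\subsection{Three Lagrangian tori}\label{subsec:tori}

Let $C_1\to\Sigma$ be the double cover obtained by cutting along $a_0$ and gluing two copies crosswise. Define $C_2\to\Sigma$ in the same way using $a_2$. Let $t_1,t_2$ be the deck involutions, and let $s_1,s_2$ be the lifts of $s,s'$ which preserve each copy. Then $s_1t_1$ has no fixed points, as the fixed points of $s$ are not on $a_0$. Also $s_2$ has no fixed points, as it exchanges the two lifts of $a_2$. So the group
\[
\Gamma=\{1,\ (t_1,t_2),\ (s_1,s_2),\ (s_1t_1,s_2t_2)\}
\]
acts freely on $C_1\times\overline C_2$. Let $X_0$ be the quotient. It has Euler characteristic $4$ and signature $0$, and
\begin{equation}\label{eq:h1}
H_1(X_0;\Q)=H_1(\Sigma;\Q)^s\oplus H_1(\Sigma;\Q)^{s'}\cong\Q^4.
\end{equation}

There is a map $X_0\to M/\gamma$ of degree two. Forms and classes on $M$ which are invariant under $\gamma$ induce forms and classes on $X_0$, with the same intersection numbers. We keep the same notation for them. The set $M^\circ=(\Sigma\setminus a_0)\times(\overline\Sigma\setminus a_2)$ has four lifts to $C_1\times\overline C_2$, each preserved by $(s_1,s_2)$. So $X_0$ contains two disjoint copies $O_1,O_2$ of $M^\circ/\gamma$. Each $O_i$ contains a copy $W_i$ of $W$.

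We modify $\omega_1$ in $W_1$ and $W_2$. Let $\chi,\chi_1$ be cutoff functions of $(u,u')$ with values in $[0,1]$, supported in the open square. We take $\chi=1$ for $|u|,|u'|\leq1/2$, and $\chi_1=1$ on the support of $\chi$. The functions
\[
j_1=\frac{\theta'}{2\pi}-k(\theta),\qquad j_2=\frac{\theta}{2\pi}-k(\theta)
\]
are single-valued on the region $|y|<\pi$. For a constant $\Lambda>0$, define $\omega$ on $X_0$ by
\[
\omega=\omega_1+d(\chi j_i)\wedge g(y)\,dy+\Lambda\chi_1\,du\wedge du'\qquad\text{on }W_i,
\]
and by $\omega=\omega_1$ elsewhere.

\begin{lemma}\label{lemma:form}
If $\delta$ is small, then $\Lambda$ is large, and then $n$ is large, the form $\omega$ is symplectic. Moreover it satisfies $K\cdot\omega<\sqrt{\omega^2}$ and inequality \eqref{eq:main}.
\end{lemma}

\begin{proof}
On $W_i$ we have $\omega=\delta\omega_0+\Xi+\Lambda\chi_1\,du\wedge du'$, where
\begin{equation}\label{eq:Xi}
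\Xi=d(k+\chi j_i-G)\wedge g(y)\,dy.
\end{equation}
In particular $\Xi\wedge\Xi=0$. Expanding gives
\[
\Xi=\Bigl((1-\chi)g(\theta)+\frac{\chi}{2\pi}\Bigr)g(y)\,d\theta\wedge d\theta'+g(y)\,dy\wedge dG+j_i\,g(y)\,d\chi\wedge dy.
\]
By \eqref{eq:block}, the first two terms have non-negative product with $\omega_0$. Only the first has non-zero product with $du\wedge du'$. So, for a constant $c$ independent of $n$ and $\Lambda$,
\[
\tfrac12\,\omega\wedge\omega\geq\Bigl(2\delta^2-c\,\delta\,g(y)|d\chi|+\frac{\Lambda}{2\pi}\chi\,g(y)\Bigr)\vol.
\]
As $\chi$ is smooth and non-negative, $|d\chi|^2$ is bounded by a multiple of $\chi$. Hence the right side is positive for large $\Lambda$, uniformly in $n$. The same estimate holds with $t\chi$ in place of $\chi$, for $0\leq t\leq1$. When $t=0$ it holds for all $\Lambda\geq0$. So $\omega$ is symplectic and is deformation equivalent to $\omega_1$, and its canonical class is $K$.

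The class of $\chi_1\,du\wedge du'$ is dual to a multiple of a torus $\{u,u'\text{ constant}\}$. It is therefore orthogonal to $F$, $K$ and $L$. From \eqref{eq:numbers} and \eqref{eq:omega1} we get
\[
F\cdot\omega=4n+4+\delta F\cdot\omega_0,\qquad K\cdot\omega=\delta K\cdot\omega_0,\qquad\omega^2=4n^2+2n(2+\delta L\cdot\omega_0)+O(1).
\]
Thus $K\cdot\omega<\sqrt{\omega^2}$ for large $n$, and
\[
\lim_{n\to\infty}\Bigl(F\cdot\omega-2K\cdot\omega-2\sqrt{\omega^2}\Bigr)=2+\delta\,(F-2K-L)\cdot\omega_0.
\]
This is positive for small $\delta$.
\end{proof}

Fix such $\delta$, $\Lambda$ and $n$. We define two simple closed curves in $\Sigma$.
\begin{itemize}
\item The curve $c_1\subset V$ is a graph over the coordinate $u$. In $A_1$ it is $\theta=\pi+2\pi G(u)$ for $|u|\leq1$, and it has $\theta\in[1/2,\pi]$ mod $2\pi$ for $1\leq|u|\leq2$. Outside $A_1$ it is $\theta=\nu(u)+1/2$.
\item The curve $c_2$ is $\theta=\pi+2\pi G(-u)$ in $A_1$, and agrees with $b_{12}$ elsewhere.
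\end{itemize}
These curves close up because the total change of $G$ is an integer. Let $c_3=\{u=1\}\subset A_2$, and put
\[
T_1=a_1\times c_1,\qquad T_2=c_2\times a_1,\qquad T_3=a_2\times c_3.
\]
Each $T_i$ lies in $M^\circ$ and is disjoint from $\gamma T_i$. Also $T_3$ is disjoint from $T_1\cup\gamma T_1$. We place $T_1$ and $T_3$ in $O_1$, and $T_2$ in $O_2$. They are then disjoint embedded tori in $X_0$.

\begin{lemma}\label{lemma:tori}
The tori $T_i$ are Lagrangian for $\omega$, and their Lagrangian framings are the product framings.
\end{lemma}

\begin{proof}
The form $\omega_0$ vanishes on each $T_i$, because $T_i$ is a product of curves and $\rho$ vanishes along the circles of the collars. The torus $T_3$ misses $\Delta$, $R$ and their images under $\gamma$, so it misses the supports of $\eta$ and $\vartheta$. The tori $T_1$ and $T_2$ miss these supports outside $W$. Here we use that, outside the part $|u|\leq1$ of $A_1$, the curve $c_1$ stays away from $\tilde b$, and $c_2$ stays away from $b\cup s(b)$. These separations do not depend on $w$ or $n$.

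In $W_i$, for $i=1,2$, the form $du\wedge du'$ vanishes on $T_i$. By \eqref{eq:Xi}, it suffices to show that $k+\chi j_i-G$ is locally constant on $T_i\cap\{|y|<w\}$. On $T_1$ we have $x=u'$. Where $|u'|\leq1/2$, we have $\chi=1$, and the function is $\theta'/2\pi-G(u')=1/2$. Where $|u'|\geq1/4$, the function $G$ is locally constant and we may take $\theta'=\pi$. Then $|\theta-\pi|<w$, so that $k=1/2$ and $j_1=0$. On $T_2$ we have $x=-u$, and the same argument applies with $\theta$ in place of $\theta'$.

Finally, we can move the circle factor $a_1$ or $a_2$ of $T_i$ slightly in its collar, and shift the argument of $G$ to match. This gives a family of disjoint Lagrangian tori, each a product of curves. So the two framings agree.
\end{proof}

\subsection{Surgery and the proof of Theorem \ref{thm:main}}\label{subsec:surgery}

Luttinger surgery \cite{luttinger,adk} depends on a Lagrangian torus $T$, a simple closed curve $c\subset T$ called the direction, and an integer $\ell$. It reglues a neighborhood of $T$ so that the new meridian is the old one plus $\ell c$, where $c$ is pushed off using the Lagrangian framing. The result is symplectic, and the form is unchanged outside the neighborhood. The Euler characteristic, the signature, $K\cdot\omega$ and $\omega^2$ are preserved \cite{holi}. Suppose that $T=\alpha\times\alpha'$ has the product framing. Then the surgery amounts to cutting along $\alpha\times A'$, where $A'$ is an annulus around $\alpha'$, and regluing by an $\ell$-fold twist in the direction $c$.

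Let $X_\ell$, for $\ell\geq1$, be obtained from $(X_0,\omega)$ by the following three surgeries. On $T_1$ and $T_2$, the direction is the second factor and the coefficient is $1$. On $T_3$, the direction is the first factor and the coefficient is $\ell$. The class $F$ is represented in $X_0$ by the surface lying over $\{z,s(z)\}\times\overline\Sigma$. For generic $z$ this surface misses the tori. So it defines a class $F$ in $X_\ell$, with the same value of $F\cdot\omega$.

\begin{lemma}\label{lemma:betti}
The manifold $X_\ell$ has $b_1=1$, $b^+=2$ and $K^2=8$. The torsion subgroup of $H_1(X_\ell;\Z)$ has order at least $\ell$.
\end{lemma}

\begin{proof}
Let $H=H_1(\Sigma;\Q)$. Orient the $a_i$ as the boundary of one half of $\Sigma$, and let $H_a\subset H$ be their span. In homology we have
\[
s(a_0)=a_0,\quad s(a_1)=a_2,\quad s(b_{12})=-b_{12},\qquad s'(a_1)=-a_0,\quad s'(a_2)=-a_2,\quad s'(b)=b.
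\]
Project the tori to $H_2(M/\gamma;\Q)$, viewed as the $\gamma$-invariant part of $H_2(M;\Q)$. Up to non-zero factors, $T_1$ and $T_2$ give $a_0\otimes b$ and $b_{12}\otimes a_2$ modulo $H_a\otimes H_a$. The torus $T_3$ gives the non-zero element $(a_2-a_1)\otimes a_2$ of $H_a\otimes H_a$. So the three tori are rationally independent in $X_0$. Their meridians are therefore torsion in the first homology of the complement.

Under \eqref{eq:h1}, the three directions are, up to non-zero factors,
\[
(0,\ b+a)\ \text{ for some }a\in H_a,\qquad(0,\ a_1-a_0),\qquad(a_0,\ 0).
\]
These are independent. Hence $b_1(X_\ell)=4-3=1$. The Euler characteristic is $4$ and the signature is $0$, so $b^+=2$ and $K^2=8$. The last surgery imposes the relation that $\ell$ times a class of infinite order equals a torsion class. This gives the bound on the torsion.
\end{proof}

\begin{lemma}\label{lemma:kneser}
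The manifold $X_\ell$ is aspherical, and $F$ is a genus bound on $X_\ell$.
\end{lemma}

\begin{proof}
Let $\widetilde X\to X_\ell$ be the fourfold cover obtained by doing the surgeries on all lifts of the tori to $C_1\times\overline C_2$. The surgeries on the lifts of $T_1$ and $T_2$ are regluings by fiberwise Dehn twists. After them we still have a surface bundle over $C_1$, with fiber of genus three.

The lifts of $a_1$ and $a_2$ cut $C_1$ into two subsurfaces $S_1,S_2$, each of Euler characteristic $-2$. Let $M_j$ be the part of the bundle over $S_j$. The lifts of $T_3$ lie in the common boundary of $M_1$ and $M_2$, and the remaining surgeries only change the gluing along this boundary. Each $M_j$ is aspherical, and its boundary components are aspherical and $\pi_1$-injective. Hence $\widetilde X$ and $X_\ell$ are aspherical.

The preimage $\widetilde F$ of $F$ consists of two fibers in each $M_j$. Consider a map to $\widetilde X$ from a closed, connected, oriented surface $C$ of positive genus. Homotope it to be transverse to $\partial M_1$, with the fewest possible circles in the preimage. These circles cut $C$ into pieces $D_i$. No piece is a disk, because $\pi_2(M_j,Y)=0$ for each boundary component $Y$ of $M_j$, so that a disk could be pushed across $Y$.

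Each $D_i$ projects to $S_1$ or $S_2$, taking boundary to boundary, with some degree $d_i$. Kneser's inequality \cite{kneser} says that a map of degree $d$ between closed oriented surfaces $C'\to C''$ of positive genus satisfies $|d|\,|\chi(C'')|\leq|\chi(C')|$. Applied to the doubles, it gives $2|d_i|\leq-\chi(D_i)$. Therefore
\[
\widetilde F\cdot[C]=\sum 2d_i\leq-\sum\chi(D_i)=-\chi(C).
\]
For a surface mapping to $X_\ell$, pull back the fourfold cover and apply this to each component. Both sides of the inequality are multiplied by four.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Lemmas \ref{lemma:form}, \ref{lemma:betti} and \ref{lemma:kneser}, each $(X_\ell,\omega)$ satisfies the hypotheses of Theorem \ref{thm:obstruction}. By Lemma \ref{lemma:betti}, the $X_\ell$ have infinitely many homotopy types.

Let $\mathcal U$ be a small neighborhood of $[\omega]$. Each class $\alpha\in\mathcal U$ is represented by a symplectic form with canonical class $K$, and satisfies the two strict inequalities of Theorem \ref{thm:obstruction}. Let $\omega'$ be any symplectic form in the class $\alpha$, with canonical class $K'$. By Taubes \cite{taubes-more}, $K'$ is a Seiberg--Witten basic class, and every basic class has product at most $K\cdot\alpha$ with $\alpha$. Also $(K')^2=8$. So $\omega'$ satisfies the hypotheses of Theorem \ref{thm:obstruction} as well.
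\end{proof}

\appendix

\section{Reducibles over a rectangle}\label{appendix}

This appendix proves Proposition \ref{prop:curves}, and uses its notation. The analytic input is the work of Taubes \cite{taubes-more,taubes-swgr}. The topological input is a simple case of the wall-crossing formula for families \cite{liliu-family,bk}, whose proof we recall.

\bigskip
\noindent\textbf{The equations}

\smallskip
\noindent Let $g_t$ be the metric defined by $\sigma_t$ and $J_t$. Let $H_t^+\subset H^2(Z;\R)$ be the plane of its self-dual harmonic forms, which contains $[\sigma_t]$. Write $B_t^+$ for the orthogonal projection of a class $B$ to $H_t^+$.

Twist the canonical spin$^c$ structure by a line bundle with first Chern class $B$. For $t\in[0,1]$ and $r>0$, consider the equations
\begin{equation}\label{eq:sw}
D_A\Psi=0,\qquad F_A^+=F_{A_0}^++q(\Psi)-4\pi i\,r\,\sigma_t.
\end{equation}
Here $A$ is a connection on the determinant line, and $A_0$ is Taubes's canonical connection for $(\sigma_t,J_t)$. A reducible solution exists exactly when
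\[
\mathcal V(t,r):=B_t^+-r[\sigma_t]\in H_t^+
\]
is zero. The expected dimension of the moduli space is $d=B^2-K_Z\cdot B$. Since $1-b_1+b^+=2$, the Dirac operator has complex index $d/2+1$. We use three facts.

\begin{enumerate}
\item[(A)] There is an $r_0$, independent of $B$, such that \eqref{eq:sw} has no solution if $r\geq r_0$ and $B\cdot\sigma_t<0$. This is the estimate of \cite{taubes-more}. Indeed, write $\Psi=\sqrt r\,(\psi_0,\psi_2)$ according to the splitting into forms of type $(0,0)$ and $(0,2)$. The Weitzenb\"ock formula gives
\[
c\int_Z\bigl(|\nabla\psi_0|^2+r|\psi_2|^2\bigr)\leq B\cdot\sigma_t+c'\int_Z|\psi_2|\,|\nabla\psi_0|,
\]
where $c>0$ is universal and $c'$ depends only on the Nijenhuis tensor of $J_t$.

\item[(B)] If \eqref{eq:sw} has a solution with $r=r_0$, then $|B_t^+|$ is bounded by a constant independent of $B$ and $t$. This follows from the standard pointwise bound on $\Psi$, see \cite{km}, which bounds $F_A^+$.

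\item[(C)] Fix $B\neq0$. If there are solutions at $(t_i,r_i)$, with $t_i\to t$ and $r_i\to\infty$, then $B$ is represented by a $J_t$-holomorphic curve. This is Taubes's compactness theorem \cite[Thm.~1.3]{taubes-swgr}, in the form used for families. It is stated there for a fixed pair $(\sigma,J)$. The constants in its proof depend only on $B$ and on bounds for the geometry, and so they are uniform along a compact path.
\end{enumerate}

\medskip
\noindent\textbf{Proof of Proposition \ref{prop:curves}}

\smallskip
\noindent Take $B=B_k$ with $k$ large, and suppose that $B$ is not represented by a $J_t$-holomorphic curve for any $t$. Consider the rectangle $\mathcal R=[0,1]\times[r_0,r_1]$, where $r_1$ is large.

\medskip
\noindent\textbf{Step 1\;\;} There are no solutions over $\partial\mathcal R$. On the sides $t=0,1$, this follows from (A) and hypothesis (i). On the side $r=r_1$ it follows from (C). The class $\beta$ is non-zero and has square zero, so its projection to every maximal positive subspace is non-zero. Hence $|B_t^+|\to\infty$ as $k\to\infty$, uniformly in $t$. So (B) rules out solutions on the side $r=r_0$.

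\medskip
\noindent\textbf{Step 2\;\;} The winding number of $\mathcal V$ around $\partial\mathcal R$ is $\pm1$. Give the planes $H_t^+$ an orthogonal frame whose first vector is $[\sigma_t]$. On the three sides $t=0$, $t=1$ and $r=r_1$ we have $\mathcal V\cdot\sigma_t<0$, so $\mathcal V$ lies in the left half-plane. On the remaining side, $\mathcal V/\lambda_k$ is uniformly close to $\beta_t^+$. So the winding number is that of the path $\beta_t^+$, closed up in the left half-plane.

To compute it, we may deform the $H_t^+$ through positive planes containing $[\sigma_t]$. During such a deformation the projection of $\beta$ is never zero, and its endpoints stay in the left half-plane. These planes correspond to the positive lines in $\sigma_t^\perp$, which form a contractible set. So we may replace $H_t^+$ by the span of $[\sigma_t]$ and $\xi_t$. The coordinates of the projection are then positive multiples of $\beta\cdot\sigma_t$ and $\beta\cdot\xi_t$. By hypothesis (ii), this path crosses the positive horizontal axis exactly once.

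\medskip
\noindent\textbf{Step 3\;\;} We show that Steps 1 and 2 are incompatible. Fix a loop which generates $H_1(Z;\Z)$ modulo torsion. Restrict to configurations for which the induced connection on the twisting line bundle has a given holonomy around this loop. This cuts each circle of reducible solutions down to one point.

Add to \eqref{eq:sw} a small generic family of self-dual forms. By compactness, there are still no solutions over $\partial\mathcal R$. The perturbed section $\mathcal V$ has transverse zeros, and by Step 2 their number is odd. We may assume that the irreducible solutions over $\mathcal R$ are regular, so that they form a manifold of dimension $d+2-1$. Since $d\geq0$, we may also assume that the Dirac operator is surjective at each of the finitely many reducibles. A neighborhood of each reducible in the moduli space is then a cone on $\mathbb{CP}^{d/2}$.

Removing these cones leaves a compact manifold whose boundary is an odd number of copies of $\mathbb{CP}^{d/2}$. The first Chern class of the base point fibration is defined on this manifold, and it restricts to a generator on each boundary component. Its $(d/2)$-th power therefore has odd value on the boundary. This is impossible, because the boundary is null-homologous mod $2$. \qed

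\end{document}
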